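\documentclass[a4paper,10pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1.0in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sper}{Sper}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\cd}{cd}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

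\title{Cohomological Dimension and Hilbert's 17th Problem\\ for Meromorphic Functions on Rigid Analytic Stein Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a complete non-archimedean field of characteristic different from $2$ and of finite cohomological $2$-dimension. We prove that the field of meromorphic functions on an integral quasi-Stein space over $k$, for example an affine space or an open polydisc, has finite cohomological $2$-dimension. The bound depends only on $k$ and on the dimension of the space. We then solve Hilbert's 17th problem for such spaces: over a real closed complete field, every non-negative analytic function is a sum of boundedly many squares of meromorphic functions. Both results follow from a nilpotence theorem for locally trivial quadratic forms, which we prove by gluing perfect complexes over non-noetherian rings of analytic functions.
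\end{abstract}

\tableofcontents

\section{Introduction}

In a series of recent papers, Benoist studies the arithmetic of fields of meromorphic functions in complex geometry. He determines their cohomological dimension for Stein compacta \cite{Ben23} and for Stein surfaces \cite{Ben24}, and he computes the \'etale cohomology of Stein algebras \cite{Ben26}. These results are closely tied to the analytic version of Hilbert's 17th problem, which asks whether a non-negative analytic function is a sum of squares of meromorphic functions. That problem was solved for germs by Risler \cite{Ris} and on compact manifolds by Ruiz \cite{Rui} and Jaworski \cite{Jaw}. In the non-compact case it is bound up with uniform bounds for the number of squares \cite{ABFR}.

This paper treats the same two questions in rigid analytic geometry, in every dimension and without any compactness hypothesis. Let $k$ be a field of characteristic different from $2$, complete for a non-trivial non-archimedean absolute value. We work with the following class of spaces, introduced by Kiehl:

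\begin{definition}[\cite{Kie}]
A rigid analytic space $X$ over $k$ is \textit{quasi-Stein} if it has an admissible covering by affinoid subspaces $X_1\subset X_2\subset\cdots$ such that each map $\cO(X_{m+1})\to\cO(X_m)$ has dense image.
\end{definition}

Affine spaces, open polydiscs, open polyannuli and Drinfeld's symmetric spaces are all quasi-Stein. If $X$ is \textit{integral}, that is, reduced and irreducible, then $\cO(X)$ is a domain. Its fraction field is the field $\cM(X)$ of meromorphic functions on $X$. Put $\beta(n)=(n+2)^{n(n+3)}$. Our first result is the following:

\begin{theorem}\label{main cd}
Let $X$ be an integral quasi-Stein space of dimension $n$ over $k$, and assume that $s=\cd_2k$ is finite. Then
\[\cd_2\cM(X)<\beta(n)(s+1).\]
\end{theorem}

For instance, the theorem applies to the field of meromorphic functions on $\mathbb{C}_p^n$, and to the fraction field of the algebra of locally analytic distributions on $\mathbb{Z}_p^n$. The case $p=2$ is allowed.

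A \textit{real point} of $X$ is a point $x\in X$ together with an ordering of its residue field. If $k$ is real closed, such as the completion of the field of real Puiseux series, then the real points are the elements of $X(k)$. Our second result establishes the Artin--Lang property for $\cM(X)$ and solves Hilbert's 17th problem:

\begin{theorem}\label{main real}
Let $X$ be an integral quasi-Stein space of dimension $n$ over $k$, and assume that $s=\cd_2k(\sqrt{-1})$ is finite.
\begin{enumerate}[(i)]
\item If $f_1,\dots,f_r\in\cO(X)$ are all positive for some ordering of $\cM(X)$, then they are all positive at some real point of $X$.
\item If $f\in\cO(X)$ is non-negative at every real point of $X$, then $f$ is a sum of $2^{\beta(n)(s+1)}$ squares in $\cM(X)$.
\end{enumerate}
\end{theorem}

For affinoid $X$, both theorems follow from Weierstrass preparation by arguments of Artin \cite[XIX.6]{SGA4} and Risler \cite{Ris}, which we reproduce in Section~\ref{applications}. These arguments do not apply to an entire function of several variables, whose zero set need not be finite over a hyperplane. We know of no earlier result of this kind for affine spaces or open polydiscs of dimension at least $2$.

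Two limitations should be stated. The bound in Theorem~\ref{main cd} is far from the value $n+s$ that the affinoid case leads one to expect, and we do not prove that value. Moreover, our method rests on quadratic forms and says nothing about odd primes.

Let us explain how the theorems are proved. Write $R=\cO(X)$. We test a quadratic form over $R[1/f]$ on two kinds of noetherian rings: the affinoid algebras $\cO(X_m)$, and the completions of $R$ at the generic points of proper analytic subsets. A class in the Grothendieck--Witt ring $\GW(R[1/f])$ is called \textit{locally trivial} if it vanishes in all residue fields of these rings in which $f\neq0$. The central statement, which needs no cohomological hypothesis on $k$, is the following (see Section~\ref{nilpotence section}):

\begin{theorem}\label{main nil}
Let $X$ be an integral quasi-Stein space of dimension $n\geq1$ and $f\in R$ a non-zero function. Then every product of $(n+2)n^{2n}$ locally trivial classes in $\GW(R[1/f])$ vanishes in $\GW(\cM(X))$.
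\end{theorem}

One would like to build isotropic vectors by successive approximation on the $X_m$. This fails, because the order of the poles along $f=0$ can grow at each step. We therefore remove the poles first. At the generic points of their infinitely many components, we glue a product of locally trivial classes to the trivial class over an infinite product of complete local rings. Cancellation for quadratic spaces keeps the ranks bounded, so the result is again defined over an open subscheme of $\Spec R$. After $n$ such steps we reach a unimodular form over $R$. Successive approximation now works, and splits off hyperbolic planes until the rank is $2n+2$. The theorem of Arason and Pfister then shows that what remains is hyperbolic over $\cM(X)$.

Section~\ref{reminders} collects the results that we quote. In Section~\ref{quadratic} we prove the cancellation and gluing statements for quadratic spaces. Section~\ref{completions} describes the completion of $R$ along an analytic subset. We prove Theorem~\ref{main nil} in Section~\ref{nilpotence section} and deduce Theorems~\ref{main cd} and \ref{main real} in Section~\ref{applications}.

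We use the following conventions throughout:
\begin{itemize}
\item Rings are commutative, and $2$ is invertible on all rings and schemes. Quasi-affine schemes are quasi-compact.
\item A \textit{quadratic space} is a finite locally free module with a unimodular symmetric bilinear form $b$. We write $\HH^r$ for the orthogonal sum of $r$ hyperbolic planes. For a field $F$, we write $I^N(F)$ for the $N$-th power of the fundamental ideal of its Witt ring.
\item For a quasi-Stein space $X$, we fix a covering as in the definition and put $A_m=\cO(X_m)$ and $R=\cO(X)=\varprojlim A_m$. We abbreviate $\Gamma(X,-)$ to $\Gamma$.
\item For a finitely generated ideal $\fa\subset R$, the symbol $V(\fa)$ denotes its zero set \textit{in $X$}, while $D(\fa)$ denotes the open subscheme \textit{of $\Spec R$} on which it is the unit ideal.
\end{itemize}

\section{Reminders on quasi-Stein spaces and quadratic forms}\label{reminders}

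This section contains no new results. We begin with Kiehl's Theorems A and B.

\begin{theorem}[\cite{Kie}, Satz 2.4]\label{kiehl}
Let $\cF$ be a coherent sheaf on a quasi-Stein space $X$. Then $\Gamma(\cF)$ generates the $A_m$-module $\cF(X_m)$ for every $m$, and $H^i(X,\cF)=0$ for $i>0$.
\end{theorem}

Thus $\Gamma$ is exact on coherent sheaves, and $\Gamma(\fa\cO_X)=\fa$ for every finitely generated ideal $\fa\subset R$. In particular, $V(\fa)=\emptyset$ implies $\fa=R$. Applying the first assertion to kernels of maps $\cO_X^r\to\cO_X$, we see that each $A_m$ is flat over $R$. Spaces that are finite over $X$, such as closed subspaces, are again quasi-Stein.

We use the theory of irreducible components from \cite{Con}. The components of an analytic subset form a locally finite family. An integral space is equidimensional, and its proper analytic subsets are nowhere dense and of smaller dimension. By Theorem~\ref{kiehl}, a quasi-Stein space is integral if and only if its ring of functions is a domain.

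Next we turn to quadratic spaces on a quasi-affine scheme $Y$. The \textit{Grothendieck--Witt ring} $\GW(Y)$ is the Grothendieck group of quadratic spaces, modulo the relations that identify a metabolic space with the hyperbolic space on its Lagrangian \cite{Kne}. It takes cofiltered limits with affine transition maps to colimits. If $Y=\Spec B$, the additional relations are automatic, and every quadratic space is an orthogonal summand of some $\HH^r$. Hence every element of $\GW(B)$ has the form $[E]-[\HH^r]$, and it vanishes if and only if $E\perp\HH^t\cong\HH^{r+t}$ for some $t$.

If $B$ is complete with respect to an ideal $J$, then isometries modulo $J$ lift to $B$, because the scheme of isometries is smooth. So in this case the map $\GW(B)\to\GW(B/J)$ is injective.

We also need the groups with supports, which are defined by means of perfect complexes. It is essential for us that no noetherian hypothesis is required.

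\begin{theorem}[\cite{Sch10}, \S10, and \cite{Sch17}, \S\S5, 8, 9]\label{schlichting}
Let $Y$ be a quasi-affine scheme and $Z\subset Y$ a closed subset with quasi-compact complement $U$. There are abelian groups $\GW_i(Y\text{ on }Z)$ for $i\in\mathbb{Z}$, contravariant in the pair $(Y,Z)$, with $\GW_0(Y\text{ on }Y)=\GW(Y)$ and $\GW_i(Y\text{ on }\emptyset)=0$. They have the following properties.
\begin{enumerate}[(i)]
\item There is a natural exact sequence
\[\GW_0(Y\text{ on }Z)\to\GW(Y)\to\GW(U)\to\GW_{-1}(Y\text{ on }Z).\]
\item If $p:Y'\to Y$ induces an equivalence between the derived categories of perfect complexes supported on $Z$ and on $p^{-1}Z$, then it induces isomorphisms $\GW_i(Y\text{ on }Z)\cong\GW_i(Y'\text{ on }p^{-1}Z)$.
\item The tensor product induces natural pairings
\[\GW_0(Y\text{ on }Z_1)\times\GW_0(Y\text{ on }Z_2)\to\GW_0(Y\text{ on }Z_1\cap Z_2).\]
\end{enumerate}
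\end{theorem}

Here the groups of negative degree are those of the Karoubi--Grothendieck--Witt spectrum of \cite[\S8]{Sch17}. Finally, we record the facts about fields that we use.

\begin{theorem}\label{fields}
Let $F$ be a field and $N\geq1$.
\begin{enumerate}[(i)]
\item A non-zero anisotropic form whose class lies in $I^N(F)$ has dimension at least $2^N$.
\item We have $\cd_2F<N$ if and only if $I^N(F')=0$ for every finite separable extension $F'/F$.
\item If $\cd_2F(\sqrt{-1})<N$, then an element of $I^N(F)$ whose signatures all vanish is zero.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is the theorem of Arason and Pfister \cite{AP}. It implies $\bigcap_jI^j(F)=0$. Part (ii) follows from this, from the Milnor conjecture $I^j/I^{j+1}\cong H^j(-,\mathbb{Z}/2)$ proved in \cite{Voe,OVV}, and from the description of $\cd_2$ by Sylow subgroups \cite[I.3--4]{Ser}. In (iii), the exact sequence of the extension $F(\sqrt{-1})/F$ shows that cup product with $(-1)$ is injective on $H^j(F,\mathbb{Z}/2)$ for $j\geq N$. Hence multiplication by $2$ is injective on $I^N(F)$. By Pfister's local-global principle \cite[VIII.3]{Lam}, an element with vanishing signatures is killed by a power of $2$.
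\end{proof}

\section{Quadratic spaces over rings of bounded dimension}\label{quadratic}

In this section we develop the algebraic tools for the main proof. We first study hyperbolic pairs, and then deduce gluing and nilpotence statements from Theorem~\ref{schlichting}.

\subsection{Hyperbolic pairs}

A \textit{hyperbolic pair} in a quadratic space is a pair $(w,w')$ of isotropic vectors with $b(w,w')=1$. Let $e_1,e_1',\dots,e_r,e_r'$ be the standard basis of $\HH^r$ over a ring $B$. For a basis vector $u$ and a vector $z$ orthogonal to the coordinate plane containing $u$, consider the Eichler transvection
\[T_{u,z}(w)=w+b(w,u)z-b(w,z)u-\tfrac12b(z,z)b(w,u)u.\]
These isometries generate a group $G_r(B)$. The next lemma goes back to Roy \cite{Roy} and Bass \cite{Bas73}. We prove it in the form that we need.

\begin{lemma}\label{transitive}
If $B$ is noetherian of dimension at most $d$ and $r\geq d+2$, then $G_r(B)$ acts transitively on the hyperbolic pairs of $\HH^r$. In particular, $E\perp\HH\cong\HH^r$ implies $E\cong\HH^{r-1}$.
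\end{lemma}

\begin{proof}
Let $(w,w')$ be a hyperbolic pair, and write $w=\sum(x_ie_i+y_ie_i')$. The group $G_r(B)$ contains the maps $(x,y)\mapsto(gx,{}^tg^{-1}y)$ for elementary matrices $g$, and these maps preserve the ideal $J=(x_1,\dots,x_r)$. By Bass's stable range theorem \cite[V.3]{Bas68}, the elementary group is transitive on unimodular vectors of length $r$ over $B$ and over its quotients. As $y$ is unimodular modulo $J$, we may assume that $y\equiv(0,\dots,0,1)$ modulo $J$.

By prime avoidance, we can choose $c_1,\dots,c_{r-1}$ successively so that every prime which contains $x_1+c_1x_r,\dots,x_j+c_jx_r$ but not $x_r$ has height at least $j$. For $j=r-1$ there is no such prime. We apply the corresponding elementary matrix. The congruence for $y$ is preserved, and now $(x_1,\dots,x_{r-1})$ has the same radical as $J$. Therefore $(x_1,\dots,x_{r-1},y_r)$ is unimodular.

The definition of $G_r(B)$ is symmetric in $e_r$ and $e_r'$. Exchanging their names, we may assume that $x$ is unimodular, and then that $x=(1,0,\dots,0)$. Since $w$ is isotropic, we get $y_1=0$, so $w=T_{e_1',z}(e_1)$ for $z=\sum_{i\geq2}y_ie_i'$. We may thus assume that $w=e_1$. Then $w'=T_{e_1,z'}(e_1')$, where $z'$ is the component of $w'$ in the last $r-1$ planes, and $T_{e_1,z'}$ fixes $e_1$.
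\end{proof}

\begin{corollary}\label{uniform}
\leavevmode
\begin{enumerate}[(i)]
\item Let $B$ be noetherian of dimension at most $d$. If $[E]=[\HH^r]$ in $\GW(B)$, then $E\perp\HH^{d+1}\cong\HH^{r+d+1}$.
\item Let $(B_\nu)$ be a family of noetherian rings of dimension at most $d$. Then the map $\GW(\prod B_\nu)\to\prod\GW(B_\nu)$ is injective.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), start from $E\perp\HH^t\cong\HH^{r+t}$ with $t\geq d+1$ and cancel planes by Lemma~\ref{transitive}. For (ii), let $[E]-[\HH^r]$ lie in the kernel. Since $E$ is finite projective, it is the product of the modules $E\otimes B_\nu$. The isometries provided by (i) therefore assemble to an isometry $E\perp\HH^{d+1}\cong\HH^{r+d+1}$.
\end{proof}

The transvections depend polynomially on $z$, so they can be approximated. They take over the role that sprays play in complex Oka theory.

\begin{proposition}\label{oka}
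Let $X$ be a quasi-Stein space of dimension at most $n$, and let $x\in\GW(R)$ vanish in $\GW(A_m)$ for every $m$. Then $x=[E]-[\HH^{n+1}]$ for a quadratic space $E$ such that $E\otimes_RA_m\cong\HH^{n+1}$ for every $m$.
\end{proposition}

\begin{proof}
By Corollary~\ref{uniform}(i), we can write $x=[E]-[\HH^r]$ with $r\geq n+1$ and $E_m:=E\otimes_RA_m\cong\HH^r$ for every $m$. Suppose that $r\geq n+2$. It suffices to find a hyperbolic pair in $E$. Indeed, its orthogonal complement becomes $\HH^{r-1}$ over each $A_m$ by Lemma~\ref{transitive}, so we may then lower $r$ by one.

Fix Banach norms on the modules $E_m$. We construct hyperbolic pairs $p_m\in E_m^2$ such that the images of $p_m$ and $p_{m+1}$ in $E_j^2$ differ by at most $2^{-m}$ for all $j\leq m$. Choose $p_1$ arbitrarily. Given $p_m$, identify $E_{m+1}$, and hence $E_m$, with $\HH^r$. By Lemma~\ref{transitive}, we have
\[p_m=T_{u_1,z_1}\cdots T_{u_l,z_l}(e_1,e_1'),\]
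where the $z_i$ have coordinates in $A_m$. Replacing these coordinates by sufficiently close elements of $A_{m+1}$ gives the required pair $p_{m+1}$. The sequence converges in $E^2=\varprojlim E_j^2$, and its limit is a hyperbolic pair.
\end{proof}

\subsection{Gluing and nilpotence}

Let us call a morphism $p:Y'\to Y$ of quasi-affine schemes \textit{excisive along $Z$} if it satisfies the hypothesis of Theorem~\ref{schlichting}(ii). The inclusion of a quasi-compact open neighborhood of $Z$ is excisive by \cite[2.6.3]{TT}. In the affine case we have the following well-known criterion:

\begin{lemma}\label{koszul}
Let $B\to B'$ be a ring map, and let $K$ be the Koszul complex of $b_1,\dots,b_r\in B$. If $K\to K\otimes_BB'$ is a quasi-isomorphism, then $\Spec B'\to\Spec B$ is excisive along the zero set of the $b_i$.
\end{lemma}

\begin{proof}
The categories of perfect complexes with the given supports are generated, as thick subcategories, by $K$ and by $K\otimes_BB'$; see \cite[\S6]{BN}. The map $M\to M\otimes^L_BB'$ is a quasi-isomorphism for every $M$ in the first category, and in particular for $M=K^\vee\otimes_BK$. Hence base change is fully faithful. Its essential image is thick and contains a generator.
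\end{proof}

\begin{lemma}\label{gluing}
Let $p:Y'\to Y$ be excisive along $Z$, and put $U=Y\setminus Z$.
\begin{enumerate}[(i)]
\item Classes $u\in\GW(U)$ and $y'\in\GW(Y')$ that agree on $p^{-1}U$ are induced by a common class in $\GW(Y)$.
\item If $x\in\GW(Y)$ vanishes on $U$ and $y\in\GW(Y)$ vanishes on $Y'$, then $xy=0$.
\end{enumerate}
Moreover, if $Y$ is covered by quasi-compact open subschemes $U_1,\dots,U_r$ and $y_i\in\GW(Y)$ vanishes on $U_i$, then $y_1\cdots y_r=0$.
\end{lemma}

\begin{proof}
We use Theorem~\ref{schlichting}. In (i), the boundary of $u$ vanishes after pullback to $Y'$, so it vanishes. Thus $u$ extends to some $y\in\GW(Y)$. The difference $y'-p^*y$ comes from $\GW_0(Y'\text{ on }p^{-1}Z)\cong\GW_0(Y\text{ on }Z)$, and we add the corresponding class to $y$. In (ii), lift $x$ to $\tilde x\in\GW_0(Y\text{ on }Z)$. Then $\tilde xy$ vanishes on $Y'$, so it is zero. For the last assertion, lift $y_i$ to a class supported on $Y\setminus U_i$. The product of these lifts has empty support.
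\end{proof}

The following lemma is a variant of the nilpotence results of Knebusch \cite{Kne} and Balmer \cite{Bal}. It requires no regularity.

\begin{lemma}\label{noetherian}
Let $B$ be noetherian of dimension at most $d$. If $x_0,\dots,x_d\in\GW(B)$ vanish in every residue field of $B$, then $x_0\cdots x_d=0$.
\end{lemma}

\begin{proof}
We use induction on $d$, starting with the zero ring for $d=-1$. The localization of $B$ at the complement of its minimal primes is a product of Artinian local rings, so $x_0$ vanishes there. Hence $x_0$ vanishes over $B[1/h]$ for some $h$ outside the minimal primes. By induction, $x_1\cdots x_d$ vanishes over $B/h$, and therefore over the $h$-adic completion $\widehat B$. The map $B\to\widehat B$ is flat and bijective modulo $h$, so Lemma~\ref{koszul} applies to it. We conclude by Lemma~\ref{gluing}(ii).
\end{proof}

\section{Completions along analytic subsets}\label{completions}

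In this section and the next, $X$ is an integral quasi-Stein space of dimension $n$. Our aim here is to produce an excisive morphism along an analytic subset of $X$ that may have infinitely many components. We start with a single component.

\begin{lemma}\label{local ring}
Let $Z\subset X$ be an integral closed subspace with ideal sheaf $\cI$, and put $\fp=\Gamma(\cI)$. Let $\fq\subset A_m$ be a prime that is minimal over $\cI(X_m)$. Then $R_\fp\to(A_m)_\fq$ is a flat local map, and $\fp$ generates the maximal ideal of $(A_m)_\fq$. The ring $R_\fp$ is noetherian of dimension at most $n$, its residue field is $\cM(Z)$, and $\Gamma(\cI^e)R_\fp=\fp^eR_\fp$ for every $e$.
\end{lemma}

\begin{proof}
By Theorem~\ref{kiehl}, we have $R/\fp=\cO(Z)$ and $\cI(X_m)=\fp A_m$. A non-zero function on $Z$ has a nowhere dense zero set, so it does not lie in $\fq$. Hence $\fq$ contracts to $\fp$, and $R_\fp\to(A_m)_\fq$ is faithfully flat. Since $Z$ is reduced, $\fp$ generates the maximal ideal of $(A_m)_\fq$. The remaining assertions descend from $(A_m)_\fq$.
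\end{proof}

We denote the completion of the local ring $R_\fp$ by $\widehat R_Z$. To treat many components at once, we need a substitute for prime avoidance.

\begin{lemma}\label{avoid}
\leavevmode
\begin{enumerate}[(i)]
\item Let $(Z_\nu)$ be a locally finite family of integral closed subspaces, and $\cG$ a coherent sheaf whose support contains none of them. Then $\cG$ is killed by some $g\in R$ that vanishes identically on no $Z_\nu$.
\item For every coherent ideal sheaf $\cJ$, there is a finitely generated ideal $\fb\subset\Gamma(\cJ)$ with the same zero set as $\cJ$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), choose points $z_\nu\in Z_\nu$ outside the support of $\cG$. They form a reduced closed subspace $\Delta$ of dimension zero, and the annihilator of $\cG$ surjects onto $\cO_\Delta$. By Theorem~\ref{kiehl}, this annihilator has a global section $g$ with $g(z_\nu)=1$ for all $\nu$.

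For (ii), we choose $h_1,h_2,\dots\in\Gamma(\cJ)$ so that every component of $V(h_1,\dots,h_j)$ that is not contained in the zero set of $\cJ$ has dimension at most $n-j$. The function $h_{j+1}$ is obtained by applying (i) to these components and to $\cO_X/\cJ$. Then $\fb=(h_1,\dots,h_{n+1})$ is as required.
\end{proof}

For the rest of the section, fix an analytic subset $Z\subset X$ with irreducible components $Z_\nu$. Let $\cI_\nu$ and $\fp_\nu$ be their ideal sheaves and their ideals in $R$, and put
\[S=R\setminus\bigcup_\nu\fp_\nu,\qquad P=\prod_\nu\widehat R_{Z_\nu}.\]
Note that $P$ is an algebra over $S^{-1}R$.

\begin{lemma}\label{generic sections}
Let $\cF$ be a coherent sheaf supported on $Z$. Then $\Gamma(\cF)_{\fp_\nu}$ is killed by a power of $\fp_\nu$, and the map
\[S^{-1}\Gamma(\cF)\to\prod_\nu\Gamma(\cF)_{\fp_\nu}\]
is bijective.
\end{lemma}

\begin{proof}
Choose a point $z_\nu\in Z_\nu$ that lies on no other component, and an integer $e_\nu\geq1$ such that $\cI_\nu^{e_\nu}$ kills the stalk of $\cF$ at $z_\nu$. Put $\cF_\nu=\cF/\cI_\nu^{e_\nu}\cF$. The sum $\bigoplus\cF_\nu$ is locally finite, and the map $\cF\to\bigoplus\cF_\nu$ is an isomorphism at each $z_\nu$. By Lemma~\ref{avoid}(i), its kernel and cokernel are killed by an element of $S$. So we may assume that $\cF=\bigoplus\cF_\nu$. Then $\Gamma(\cF)=\prod\Gamma(\cF_\nu)$, and the same lemma gives $\Gamma(\cF)_{\fp_\nu}=\Gamma(\cF_\nu)_{\fp_\nu}$. This proves the first assertion.

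Now suppose that we are given elements $h_\nu\in R\setminus\fp_\nu$. Applying Lemma~\ref{avoid}(i) to the sheaf $\bigoplus\cO_X/(h_\nu\cO_X+\cI_\nu^{e_\nu})$, we find $g\in S$ and $a_\nu\in R$ such that
\[g\equiv a_\nu h_\nu\pmod{\Gamma(\cI_\nu^{e_\nu})}\qquad\text{for all }\nu.\]
If a section $(\sigma_\nu)$ of $\cF$ satisfies $h_\nu\sigma_\nu=0$ for all $\nu$, then it is killed by $g$. This proves injectivity. A family $(\sigma_\nu/h_\nu)$ is the image of $(a_\nu\sigma_\nu)/g$, which proves surjectivity.
\end{proof}

\begin{proposition}\label{excision}
Let $\fb\subset R$ be a finitely generated ideal with $V(\fb)=Z$. Then $S^{-1}R/\fb\cong P/\fb P$, and $\Spec P\to\Spec S^{-1}R$ is excisive along the zero set of $\fb$.
\end{proposition}

\begin{proof}
Let $K$ be the Koszul complex of a finite set of generators of $\fb$. Its homology modules are the global sections of coherent sheaves supported on $Z$. By Lemmas~\ref{local ring} and \ref{generic sections}, the modules $H_j(K)_{\fp_\nu}$ have finite length, so they do not change under completion. Hence
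\[H_j(K\otimes_RS^{-1}R)\cong\prod_\nu H_j(K)_{\fp_\nu}\cong\prod_\nu H_j(K\otimes_R\widehat R_{Z_\nu})\cong H_j(K\otimes_RP).\]
The case $j=0$ is the first assertion, and the second follows from Lemma~\ref{koszul}.
\end{proof}

\section{Nilpotence of locally trivial classes}\label{nilpotence section}

We now prove Theorem~\ref{main nil}. Assume that $n\geq1$. The induction needs local triviality on arbitrary quasi-compact open subschemes of $\Spec R$.

\begin{definition}
A \textit{test ring} of $X$ is one of the $R$-algebras $A_m$, or one of the $R$-algebras $\widehat R_Z$ with $Z\subsetneq X$ an integral closed subspace. A \textit{test field} is the residue field of a test ring at a prime ideal.

Let $\fa\subset R$ be a non-zero finitely generated ideal. A class in $\GW(D(\fa))$ is \textit{locally trivial} if it vanishes in every test field $L$ with $\fa L\neq0$.
\end{definition}

The locally trivial classes form an ideal, and they stay locally trivial on smaller open subschemes of the same kind. They have rank zero at the generic point, because the residue field of $A_m$ at a minimal prime contains $\cM(X)$. The main step is to make the set of poles smaller.

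\begin{proposition}\label{step}
Let $\fa\subset R$ be a non-zero finitely generated ideal with $V(\fa)\neq\emptyset$. Let $y$ be a product of $n^2$ locally trivial classes in $\GW(D(\fa))$. Then there are a finitely generated ideal $\fa'$ with $\dim V(\fa')<\dim V(\fa)$ and a locally trivial class in $\GW(D(\fa'))$ that has the same image as $y$ in $\GW(\cM(X))$.
\end{proposition}

Here the empty set has dimension $-1$.

\begin{proof}
We apply the notation of Section~\ref{completions} to $Z=V(\fa)$ and write $\widehat R_\nu$ for $\widehat R_{Z_\nu}$. Group the factors of $y$ as $y=y_1\cdots y_n$, where each $y_i$ is a product of $n$ locally trivial classes.

\textit{Step 1: $y$ vanishes on an open subscheme of $\Spec P$.} The ideal $\fa\widehat R_\nu$ is an ideal of definition, and $\dim\widehat R_\nu\leq n$. Choose elements $t_{\nu,1},\dots,t_{\nu,n}\in\fa\widehat R_\nu$ that generate an ideal of definition. For a family $e=(e_\nu)$ of positive integers, put $t_i^e=(t_{\nu,i}^{e_\nu})_\nu\in P$. As $\fa$ is finitely generated, we have $t_i^e\in\fa P$. So our classes pull back to the open subscheme
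\[W_e=\bigcup_{i=1}^n\Spec P[1/t_i^e]\subset\Spec P.\]

The ring $\widehat R_\nu[1/t_{\nu,i}]$ is noetherian of dimension at most $n-1$, and its residue fields are test fields. By Lemma~\ref{noetherian}, the class $y_i$ vanishes over it. By Corollary~\ref{uniform}(ii), the class $y_i$ then vanishes over
\[\prod_\nu\bigl(\widehat R_\nu[1/t_{\nu,i}]\bigr)=\varinjlim_eP[1/t_i^e].\]
We fix $e$ so large that $y_i$ vanishes over $P[1/t_i^e]$ for every $i$. By the last assertion of Lemma~\ref{gluing}, the product $y$ vanishes on $W_e$.

\textit{Step 2: thickening $Z$.} The exponents $e_\nu$ may be unbounded, so $W_e$ can be smaller than the preimage of $D(\fa)$. To correct this, choose integers $d_\nu$ such that
\[\fp_\nu^{d_\nu}\widehat R_\nu\subset(t_{\nu,1}^{e_\nu},\dots,t_{\nu,n}^{e_\nu}).\]
The ideal sheaf $\cJ=\fa\cO_X\cap\bigcap_\nu\cI_\nu^{d_\nu}$ is coherent, because the family $(Z_\nu)$ is locally finite. Its zero set is $Z$. By Lemma~\ref{avoid}(ii), there is a finitely generated ideal $\fb\subset\Gamma(\cJ)\subset\fa$ with $V(\fb)=Z$. Lemma~\ref{local ring} gives $\f\widehat R_\nu\subset\fp_\nu^{d_\nu}\widehat R_\nu$, and hence $\fb P\subset(t_1^e,\dots,t_n^e)$. Thus the preimage of $D(\fb)$ in $\Spec P$ lies in $W_e$, and $y$ vanishes on it.

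\textit{Step 3: gluing.} By Proposition~\ref{excision} and Lemma~\ref{gluing}(i), there is a class in $\GW(S^{-1}R)$ that agrees with $y$ on the preimage of $D(\fb)$ and vanishes over $P$. In particular, it vanishes over $S^{-1}R/\fb\cong P/\fb P$. Writing $S^{-1}R$ as a filtered colimit, we obtain $g\in S$ and $y'\in\GW(R[1/g])$ such that $y'$ agrees with $y$ on $D(\fb)\cap D(g)$ and vanishes over $R[1/g]/\fb$.

Put $\fa'=\fb+(g)$. By Lemma~\ref{gluing}(i) again, the classes $y|_{D(\fb)}$ and $y'$ are the restrictions of a class $y''$ on $D(\fa')=D(\fb)\cup D(g)$. Since $g$ vanishes identically on no component of $Z$, we have $\dim V(\fa')<\dim Z$.

It remains to check that $y''$ is locally trivial. Let $L$ be a test field with $\fa'L\neq0$. If $\fb L\neq0$, then $y''$ and $y$ have the same image in $\GW(L)$, and this image is zero. Otherwise the map $R\to L$ factors through $R[1/g]/\fb$, over which $y''$ vanishes.
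\end{proof}

\begin{proof}[Proof of Theorem~\ref{main nil}]
For $0\leq j\leq n$, let $N_j\subset\GW(\cM(X))$ be the set of images of the locally trivial classes on all $D(\fa)$ with $\dim V(\fa)<j$. The given classes define elements of $N_n$. Finitely many elements of $N_j$ can be represented on a common open subscheme, by taking the product of the ideals. So Proposition~\ref{step} shows that, for $j\geq1$, a product of $n^2$ elements of $N_j$ lies in $N_{j-1}$. A product $\xi$ of $(n+2)n^{2n}$ elements of $N_n$ is therefore a product of $n+2$ elements of $N_0$.

Since $V(\fa)=\emptyset$ implies $\fa=R$, the class $\xi$ is the image of a product $x$ of $n+2$ locally trivial classes in $\GW(R)$. By Lemma~\ref{noetherian}, the class $x$ vanishes over every $A_m$. By Proposition~\ref{oka}, the Witt class of $\xi$ is then represented by a form of dimension $2n+2$. This Witt class lies in $I^{n+2}(\cM(X))$, because each factor has rank zero. As $2n+2<2^{n+2}$, it vanishes by Theorem~\ref{fields}(i). Since $\xi$ has rank zero, we conclude that $\xi=0$.
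\end{proof}

\section{Cohomological dimension and sums of squares}\label{applications}

To apply Theorem~\ref{main nil}, we need to know the cohomological dimension and the orderings of the test fields. Both are noetherian questions, and we settle them first.

\subsection{Test fields}

The first lemma is proved by the algebraization method of Artin \cite[XIX.6]{SGA4}.

\begin{lemma}\label{weierstrass}
Let $K$ be a field, and let $T_d$ be either $K[[x_1,\dots,x_d]]$ or, if $K$ is complete non-archimedean, the Tate algebra $K\langle x_1,\dots,x_d\rangle$. Then $\cd_2\Frac T_d\leq\cd_2K+d$.
\end{lemma}

\begin{proof}
We use induction on $d$. Put $F=\Frac T_d$, and let $\alpha\in H^i(F,M)$, where $M$ is a finite $2$-primary Galois module and $i>\cd_2K+d$. Both $M$ and $\alpha$ are inflated from $\Gal(F'/F)$, where $F'$ is the splitting field of a monic polynomial $Q\in T_d[Y]$ with discriminant $\delta\neq0$.

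After an automorphism of $T_d$, the element $\delta$ is a unit times a Weierstrass polynomial $\omega\in T_{d-1}[x_d]$. Divide the non-leading coefficients of $Q$ by $\omega^2$ with remainder, and approximate the quotients by polynomials. We obtain a monic polynomial
\[\widetilde Q=Q+\delta^2E\in T_{d-1}[x_d][Y],\]
where $\deg E<\deg Q$ and the coefficients of $E\in T_d[Y]$ are as small as we wish.

Let $C\subset F'$ be the finite, hence complete, $T_d$-algebra generated by the roots $\rho_j$ of $Q$. In $C$, the elements $Q'(\rho_j)$ and $\rho_j-\rho_l$ with $j\neq l$ divide $\delta$. After division by $\delta Q'(\rho_j)$, the equation $\widetilde Q(\rho_j+\delta\eta)=0$ becomes
\[\eta+\frac{\delta}{Q'(\rho_j)}\Bigl(E(\rho_j+\delta\eta)+\eta^2H_j(\eta)\Bigr)=0,\]
where $H_j\in C[\eta]$ does not depend on $E$. For small $E$, the contraction principle gives a small solution $\eta_j\in C$. Put $\tilde\rho_j=\rho_j+\delta\eta_j$.

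For $j\neq l$ and small $\eta,\eta'\in C$, the difference $(\rho_j+\delta\eta)-(\rho_l+\delta\eta')$ is a unit times $\rho_j-\rho_l$. Hence the $\tilde\rho_j$ are distinct. Since $\Gal(F'/F)$ acts continuously on $C$, the same observation shows that an automorphism fixing $\tilde\rho_j$ also fixes $\rho_j$. So $F'$ is the splitting field of $\widetilde Q$ over $F$.

Let $F_0'\subset F'$ be the splitting field of $\widetilde Q$ over $(\Frac T_{d-1})(x_d)$, and put $F_1=F\cap F_0'$. Then $\Gal(F'/F)=\Gal(F_0'/F_1)$, so $\alpha$ comes from $H^i(F_1,M)$. This group vanishes by induction, as $F_1$ has transcendence degree one over $\Frac T_{d-1}$; see \cite[II.4.2]{Ser}.
\end{proof}

\begin{corollary}\label{test cd}
Let $X$ be an integral quasi-Stein space of dimension $n$. A residue field $L$ of $A_m$ satisfies $\cd_2L\leq\cd_2k+n$. A residue field $L$ of $\widehat R_Z$ satisfies $\cd_2L\leq\cd_2\cM(Z)+n$. The same inequalities hold after adjoining $\sqrt{-1}$ to the fields on both sides.
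\end{corollary}

\begin{proof}
By Noether normalization and by Cohen's structure theorem, the field $L$ is finite over the fraction field of $k\langle x_1,\dots,x_d\rangle$ or of $\cM(Z)[[x_1,\dots,x_d]]$, respectively, for some $d\leq n$. Now apply Lemma~\ref{weierstrass}.
\end{proof}

We turn to orderings, and write $\Sper B$ for the real spectrum of a ring $B$; see \cite{ABR}. By the theorem of Tarski and Seidenberg, a finitely presented ring map induces a map of real spectra that sends constructible sets to constructible sets. The next lemma adapts the argument of Risler \cite{Ris} for germs.

\begin{lemma}\label{affinoid real}
Let $A$ be a $k$-affinoid algebra. Then every non-empty constructible subset $\Sigma\subset\Sper A$ contains a real point, that is, a point supported on a maximal ideal.
\end{lemma}

\begin{proof}
The hypothesis implies that $k$ is formally real. By Hensel's lemma its residue field is formally real as well, so $|2|=1$. We use induction on $d=\dim A$, the case $d=0$ being clear. By Noether normalization and Tarski--Seidenberg, we may assume that $A=T_d$ is a Tate algebra. We may also assume that $\Sigma=\{g=0,f_1>0,\dots,f_r>0\}$. If $g\neq0$, we pass to $T_d/g$, so let $g=0$.

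After an automorphism of $T_d$, we can write $f_i=c_iu_i\omega_i$. Here $c_i\in k^\times$, the unit $u_i$ satisfies $|u_i-1|<1$, and $\omega_i\in T_{d-1}[x_d]$ is monic with power-bounded coefficients. The units $u_i$ are squares. Hence the subset of $\Sper T_{d-1}[x_d]$ on which all $c_i\omega_i$ are positive is non-empty. By induction, its image in $\Sper T_{d-1}$ contains a real point. So there are a homomorphism $T_{d-1}\to k'$ to a real closure of $k$ and an element $\xi\in k'$ such that all $c_i\omega_i(\xi)$ are positive.

The roots of the $\omega_i$ in $k'$ have absolute value at most $1$. Without changing the signs, we can replace $\xi$ by the midpoint of two consecutive roots, by a root plus or minus $1$, or by $0$. Then $|\xi|\leq1$, and $x_d\mapsto\xi$ defines a real point of $\Sigma$.
\end{proof}

For the complete local test rings we quote two results on excellent rings.

\begin{theorem}[\cite{ABR}, VII.6 and VII.7]\label{real spectra}
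\leavevmode
\begin{enumerate}[(i)]
\item If $B$ is excellent, then the closure of a constructible subset of $\Sper B$ is constructible.
\item If $B\to B'$ is a regular homomorphism of excellent rings, then generizations lift along $\Sper B'\to\Sper B$.
\end{enumerate}
\end{theorem}

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{main cd}]
We use induction on $n$. For $n=0$, the field $\cM(X)$ is finite over $k$, and $\beta(0)=1$. Let $n\geq1$, and put
\[N=(n+1)\beta(n-1)(s+1),\qquad T=(n+2)n^{2n}.\]
By induction and Corollary~\ref{test cd}, every test field $L$ satisfies
\[\cd_2L<\beta(n-1)(s+1)+n\leq N.\]
Hence $I^N(L)=0$.

Let $a_1,\dots,a_{TN}\in\cM(X)^\times$. Multiplying them by squares, we may assume that they lie in $R$. Let $f$ be their product. A product of $N$ of the classes $1-\langle a_i\rangle\in\GW(R[1/f])$ is locally trivial, since in any test field $L$ with $f\neq0$ it has rank zero and its Witt class lies in $I^N(L)$. By Theorem~\ref{main nil}, the product of all $TN$ classes vanishes in $\GW(\cM(X))$. Such products generate $I^{TN}(\cM(X))$, so this ideal is zero.

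Now let $F'$ be a finite separable extension of $\cM(X)$. We can write $F'=\Frac(R[Y]/Q)$, where $Q\in R[Y]$ is monic and irreducible over $\cM(X)$. The domain $R[Y]/Q$ is the ring of functions on a space $X'$ that is finite and flat over $X$. Thus $X'$ is an integral quasi-Stein space of dimension $n$, and the previous paragraph gives $I^{TN}(F')=0$. By Theorem~\ref{fields}(ii), we conclude that
\[\cd_2\cM(X)<TN\leq(n+2)^{2n+2}(n+2)^{(n-1)(n+2)}(s+1)=\beta(n)(s+1).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main real}]
We begin with a consequence of Theorem~\ref{main cd}. Let $Z$ be an integral quasi-Stein space of dimension $d$ over $k$. Then $\cM(Z)(\sqrt{-1})$ is the field of meromorphic functions on an irreducible component of the base change of $Z$ to $k(\sqrt{-1})$. Therefore
\begin{equation}\label{vcd}
\cd_2\cM(Z)(\sqrt{-1})<\beta(d)(s+1).\tag{$\ast$}
\end{equation}

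We prove (i) by induction on $n$, the case $n=0$ being clear. The hypothesis implies that $k$ has characteristic zero and that the $f_i$ are non-zero. Suppose that there is no real point at which all $f_i$ are positive. We claim that no test field has an ordering for which all $f_i$ are positive.

For the residue fields of $A_m$, this is Lemma~\ref{affinoid real}. Consider a test ring $B=\widehat R_Z$, and suppose that $\Sigma=\{f_1>0,\dots,f_r>0\}\subset\Sper B$ is non-empty. Elements of $B$ congruent to $1$ modulo the maximal ideal are squares, so the maximal ideal is convex at every point of $\Sper B$. Hence the closure $\overline\Sigma$ meets $\Sper\cM(Z)$. By Theorem~\ref{real spectra}(i), the intersection contains a non-empty set of the form $\{g_1>0,\dots,g_t>0\}$ with $g_j\in\cO(Z)$. We include among the $g_j$ the square of a non-zero function that vanishes on the singular locus of $Z$.

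By induction, all $g_j$ are positive at some real point $z$ of $Z$, and $z$ is then a regular point. An ordering of the residue field of a regular local ring is a specialization of an ordering of its fraction field. Choose $m$ with $z\in X_m$, and let $\fq\subset A_m$ be the prime of the component of $Z\cap X_m$ through $z$. We obtain an ordering $\gamma$ of $\Frac(A_m/\fq)$ whose restriction to $\cM(Z)$ lies in $\overline\Sigma$. As $\Sigma$ is constructible, this restriction is a specialization of a point of $\Sigma$.

Let $B'$ be the completion of $(A_m)_\fq$. By Lemma~\ref{local ring}, the map $B\to B'$ is a flat local map of complete local rings, and its closed fiber is a field of characteristic zero. It is therefore formally smooth, and hence regular by Andr\'e's theorem \cite{And}. By Theorem~\ref{real spectra}(ii), the point $\gamma\in\Sper B'$ has a generization lying over $\Sigma$. All $f_i$ are positive at the image of this generization in $\Sper A_m$. This contradicts Lemma~\ref{affinoid real} and proves the claim.

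By (\ref{vcd}) and Corollary~\ref{test cd}, there is an integer $N$ with $\cd_2L(\sqrt{-1})<N$ for all test fields $L$. Put $h=f_1\cdots f_r$ and
\[x=(1-\langle-1\rangle)^N\prod_{i=1}^r(1-\langle-f_i\rangle)\in\GW(R[1/h]).\]
Let $L$ be a test field in which $h\neq0$. The image of $x$ in $\GW(L)$ has rank zero, its Witt class lies in $I^N(L)$, and its signatures vanish by the claim. By Theorem~\ref{fields}(iii), it is zero. So $x$ is locally trivial, and Theorem~\ref{main nil} shows that it is nilpotent in $\GW(\cM(X))$. But its signature at the given ordering of $\cM(X)$ is $2^{N+r}$. This contradiction proves (i).

For (ii), we may assume that $f\neq0$. Applying (i) to $-f$, we see that $f$ is positive for every ordering of $\cM(X)$. Put $N=\beta(n)(s+1)$. The form $2^N\langle1,-f\rangle$ lies in $I^N(\cM(X))$, and its signatures vanish. By (\ref{vcd}) and Theorem~\ref{fields}(iii), it is hyperbolic. Hence $2^N\langle f\rangle\cong2^N\langle1\rangle$, and $f$ is a sum of $2^N$ squares.
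\end{proof}

\end{document}
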